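# Finite-time pinch-off in the Hele-Shaw neck equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that smooth positive solutions of $h_t+(hh_{xxx})_x=0$ can reach zero in finite time. This equation is the standard model for the neck of a Hele-Shaw or Muskat drop, and the question was posed in 1993. Pinch-off occurs for open sets of data, with or without gravity, and these sets accumulate at every profile that touches zero. For a neck held at supercritical pressure, any nonzero gravity along the neck makes every solution pinch off in finite time. The proof rests on an $\varepsilon$-regularity theorem showing that a receding meniscus cannot leave a film behind it.

## 1. Introduction

### 1.1. The problem and previous results

Gancedo, García-Juárez, Patel and Strain [9] proved that nearly circular Muskat bubbles with gravity and surface tension exist globally and become round. Three-dimensional bubbles are treated in [8]. The complementary question is whether a drop that is far from round can break.

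Break-up is expected to take place in a thin neck. The lubrication model for the thickness of such a neck is
$$h_t+(hu)_x=0,\qquad u=h_{xxx}+Bh_x+G. \tag{1.1}$$
The real constants $B$ and $G$ represent gravity across and along the layer.

For $B=G=0$, Constantin, Dupont, Goldstein, Kadanoff, Shelley and Zhou [4] asked whether smooth positive data can reach $h=0$ in finite time. Numerics and formal asymptotics say that they can [1, 6, 7, 11]. The best rigorous results are the following.

* Constantin, Elgindi, Nguyen and Vicol [5] imposed $h(\pm1)=1$ and $h_{xx}(\pm1)=P>2$. They proved that every solution pinches off in finite *or infinite* time, and noted that finite-time pinch-off was unproved.
* For $h_t+(h^nh_{xxx})_x=0$ with $n<\frac12$, Beretta, Bertsch and Dal Passo [2] proved finite-time rupture under boundary forcing.
* Hilder and Jansen [12] recently proved unforced finite-time rupture for $0<n<1$. Their construction uses a separation of scales that fails at the Hele-Shaw exponent $n=1$.

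We settle the Hele-Shaw case.

### 1.2. Results

We consider (1.1) on $\mathbb T=\mathbb R/2\pi\mathbb Z$. We also consider it on $[-1,1]$ with
$$B=0,\qquad h(\pm1,t)=1,\qquad h_{xx}(\pm1,t)=P\mp G. \tag{1.2}$$
Conditions (1.2) connect both ends of the neck to one reservoir in hydrostatic equilibrium. For $G=0$ they are the conditions of [4, 5].

A smooth positive datum, satisfying (1.2) in the second case, has a unique maximal positive solution on an interval $[0,T_*)$. If $T_*<\infty$, then $h$ extends continuously to $t=T_*$ and $h(\cdot,T_*)$ has a zero (see §6.1). We then say that $h$ *pinches off*.

**Theorem A.** *Consider (1.1) on $\mathbb T$ with any $B,G$, or (1.1)–(1.2) with any $P,G$. Let $f\in H^1$ be nonnegative and have a zero, with $f(\pm1)=1$ in the second case. For all $\eta,\tau>0$ there are $\delta>0$ and a function $m$ of the same kind, with $\|m-f\|_{H^1}<\eta$, such that every smooth positive datum with $\|h_0-m\|_{H^1}<\delta$ pinches off at a time $T_*\le\tau$.*

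The next theorem has no restriction on the data.

**Theorem B.** *If $P>2$ and $G\neq0$, then every positive solution of (1.1)–(1.2) pinches off in finite time.*

Both theorems follow from a local result that involves no boundary conditions. A *receding meniscus* on $J=[-d,d]$ is a function $m=\varphi\,1_{\{x>0\}}$, where $\varphi$ is smooth and
$$\varphi(0)=\varphi'(0)=0,\qquad \varphi''(0)>0,\qquad \varphi'''(0)>0 .$$
A *positive solution* on $J\times[0,\tau]$ is a positive function $h\in C([0,\tau];H^1(J))$ that is smooth and solves (1.1) in $(-d,d)\times(0,\tau]$.

**Theorem C.** *Let $B,G\in\mathbb R$, let $\Lambda,\tau>0$, and let $m$ be a receding meniscus on $J$. There is $\delta>0$ such that no positive solution on $J\times[0,\tau]$ satisfies both $\|h(0)-m\|_{H^1(J)}\le\delta$ and*
$$\sup_{t\le\tau}\|h(t)\|_{H^1(J)}^2+\int_0^\tau\!\!\int_J hu^2\le\Lambda. \tag{1.3}$$

Section 6 also gives explicit analytic pinching data, a sharp energy threshold, and a consequence for the Hele-Shaw free boundary problem.

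The pinch-off theorems concern the lubrication equation. We do not prove pinch-off for the full Muskat problem, and we do not identify the rate or profile of the singularity.

### 1.3. Idea of the proof

The edge of a receding meniscus moves with speed $\varphi'''(0)>0$ when $G=0$. In time $r^2$ it uncovers an interval of length comparable to $r^2$. The old film is too thin to flow into that interval, and a relative energy inequality limits how much fluid the meniscus can put there. The film just behind the edge therefore becomes much thinner.

We iterate this on the lopsided windows that extend $r^2$ behind the edge and $r$ ahead of it, with $r$ decreasing geometrically. The times $r^2$ are summable, so $h$ vanishes in finite time.

The main difficulty is to show that the meniscus does not drag a small mass along with it. This is done by a one-sided bound for the stress $hh_{xx}-\frac12h_x^2$ at the edge (Lemma 3).

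The iteration follows the classical compactness scheme of De Giorgi and Campanato. The stress form of the equation is standard; see [5]. The linearization at a parabolic meniscus was studied in [10], and its relation to the square of a second-order operator is known; see [14].

## 2. Profiles and relative energy

In Sections 2–4 we take $G=0$. Throughout, $N=34$.

### 2.1. Profiles

A *profile* is a function
$$Q(x,t)=\sum_{j=2}^Na_j(t)y^j,\qquad y=x-s(t),$$
whose parameters solve the polynomial ODE system
$$\dot s=6a_3,\qquad \dot a_j=-[y^j]\,\partial_x\big(Q\,(v-6a_3)\big),\qquad v:=Q_{xxx}+BQ_x. \tag{2.1}$$
Here $[y^j]$ denotes the coefficient of $y^j$. A profile is determined by $(s,a)$ at any one time.

Since $v=\dot s$ at $y=0$, we have $Q(v-\dot s)=O(y^3)$. Hence the residual
$$R=Q_t+(Qv)_x$$
is a polynomial divisible by $y^{N+1}$. We put $H=Q\,1_{\{y>0\}}$.

*Rescaling by $\lambda$* means replacing $h$ by $\lambda^{-2}h(\lambda x,\lambda^2t)$. It maps solutions to solutions and profiles to profiles. It replaces $B$ by $\lambda^2B$ and $a_j$ by $\lambda^{j-2}a_j$.

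Fix $M\ge1$. A profile is *$r$-admissible* if $|B|\le Mr^2$ and, at $t=0$,
$$|a_2-1|\le\tfrac14,\qquad |6a_3-2r|\le\tfrac r2,\qquad |a_j|\le Mr^{j-2}\quad(4\le j\le N).$$
The parameter $r$ is always small. Constants $C$ depend only on $M$ unless stated otherwise.

An $r$-admissible profile is the rescaling by $r$ of a profile whose coefficients lie in a fixed compact set. Those coefficients change by $O(r^2)$ in time $r^2$. Hence, for $|t|\le1$ and $|y|\le2$,
$$\begin{gathered}
1\le Q_{xx}\le3,\qquad r\le\dot s\le3r,\qquad |B|\le Mr^2,\qquad |R|+|R_x|\le Cr^{N+1},\\
|Q_{xxx}|+|Q_{xxt}|+|v|+|v_x|+|v_{xx}|\le Cr .
\end{gathered}\tag{2.2}$$
For the same reason, (2.2) remains true if $a(0)$ is changed by $O(r^{N-3/2})$.

### 2.2. The excess

Given a positive solution $h$ and a profile $Q$, set
$$g=h-H,\qquad U=u-v,\qquad W=Q_{xx}1_{\{y<0\}},\qquad e=\tfrac12g_x^2+Wh .$$
Thus $e$ controls $g_x^2$ everywhere, and it controls the mass of the film in $\{y<0\}$. For a time interval $I$, define the *excess*
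$$\mathcal E(Q;I;L,\rho)=\sup_{t\in I}\int_{-L}^{\rho}e\,dy+\int_I\int_{-L}^{\rho}hU^2\,dy\,dt .$$
Rescaling by $\lambda$ multiplies the excess of corresponding windows by $\lambda^{-3}$.

Suppose that (2.2) holds, that $L,\rho\le1$, and that $\int_{-L}^\rho e\le E$ at some time. Then $g=h\le E/L$ somewhere in $[-L,0]$, so
$$|g|\le E/L+2\sqrt E\quad\text{on }[-L,\rho]. \tag{2.3}$$
If also $|g|\le1$, then $h\le3$. Since $U=(h-Q)_{xxx}+B(h-Q)_x$, on the same interval we then have
$$\int h\,|(h-Q)_x|^2\le CE,\qquad \int h\,|(h-Q)_{xxx}|^2\le2\int hU^2+CE. \tag{2.4}$$

**Lemma 1.** *Let $\phi$ be smooth, with spatial support compactly contained in the domain of $h$. Then*
$$\begin{aligned}
\frac d{dt}\int\phi e+\int\phi hU^2={}&\frac12\int(\phi_t+v\phi_x)g_x^2-\int hU(\phi_{xx}g_x+2\phi_xg_{xx})\\
&+\int W(\phi_th+\phi_xhu)+\int\phi Z .
\end{aligned}\tag{2.5}$$
*Where (2.2) holds, the remainder satisfies*
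$$|Z|\le Cr\big(e+g^2+h|U||(h-Q)_x|\big)+Cr^{N+1}|g_x|. \tag{2.6}$$

*Proof.* The function $g$ is $C^{1,1}$ and satisfies
$$g_t+(vg+hU)_x=-R\,1_{\{y>0\}}. \tag{2.7}$$
The jump of $W$ travels with velocity $v$, so $(\partial_t+v\partial_x)W$ has no singular part. Therefore
$$\begin{aligned}
e_t+(ve)_x={}&-g_x(hU)_{xx}-W(hU)_x-\tfrac32v_xg_x^2-v_{xx}gg_x\\
&+(Q_{xxt}+vQ_{xxx})h1_{\{y<0\}}-g_xR_x1_{\{y>0\}} .
\end{aligned}$$
The last four terms go into $Z$.

The function $q=g_{xx}-W=(h-Q)_{xx}$ is smooth, and $q_x=U-B(h-Q)_x$. Two integrations by parts give
$$-\int\phi\big(g_x(hU)_{xx}+W(hU)_x\big)=-\int hU\big(\phi_{xx}g_x+2\phi_xg_{xx}-\phi_xW+\phi q_x\big).$$
Put $BhU(h-Q)_x$ into $Z$ and use $v+U=u$. ∎

## 3. Stress estimates at a fixed time

In this section primes denote spatial derivatives. The *stress* of a smooth positive function $h$ is
$$S=hh''-\tfrac12h'^2=\tfrac12(h^2)''-\tfrac32h'^2,\qquad\text{so that}\quad S'=hh''' .$$

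**Lemma 2.** *Let $h$ be smooth and positive.*

*(a) Suppose that $|S|\le\Sigma$ on a compact interval $I$, that $\int_Ih|h'''|\le\Sigma$, and that $h'^2\le2\Sigma$ at both endpoints. Then $h'^2\le2\Sigma$ on $I$, and $\int_Ihh''^2\le C\Sigma^{3/2}$.*

*(b) Let $L\le1$. Suppose that $\int_{-L}^0(h+h^2+h'^2)\le E$ and $\int_{-L}^0hh'''^2\le D$. Put $\Sigma=\sqrt{ED}+L^{-3}E$. Then*
$$|S|\le C\Sigma\ \text{ on }[-L,0],\qquad \int_{-3L/4}^{-L/4}hh''^2\le C\Sigma^{3/2}.$$

*Proof.* (a) At an interior positive maximum of $h'^2$ we have $h''=0$, and hence $h'^2=-2S$. This gives the slope bound, and then $h|h''|\le2\Sigma$. Now use
$$\int_Ihh''^2=\big[hh'h''-\tfrac13h'^3\big]-\int_Ihh'h''' .$$

(b) The oscillation of $S$ is at most $\int h|h'''|\le\sqrt{ED}$. The average of $S=\frac12(h^2)''-\frac32h'^2$ against a bump function of width $L$ is $O(L^{-3}E)$. This bounds $S$. Next choose points in $[-L,-3L/4]$ and $[-L/4,0]$ where $h'^2\le4E/L$, and apply (a) between them. ∎

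The next lemma is the key estimate. It gains a factor $\varepsilon^{1/4}$ however large the dissipation is. The spatial variable is $y$.

**Lemma 3.** *Let $A\ge1$ and $\varepsilon=r^{N-3/2}$, and let $Q$ satisfy (2.2). At a fixed time, suppose that $h$ is smooth and positive on $[-r/2,1/2]$ and that $\int_{-r/2}^{1/2}e\le A\varepsilon^2$. Put*
$$D=\int_{-r/2}^{1/2}hU^2,\qquad \omega^2=D+\varepsilon^2,\qquad \sigma^2=D+r^{-3}\varepsilon^2 .$$
*If $r$ is small in terms of $A$ and $M$, then, with $C=C(A,M)$,*
$$S(0)\le C\varepsilon^{1/4}\sigma^2, \tag{3.1}$$
$$\int_{-r/4}^0\big(|S|+h'^2\big)+\int_{-r/4}^{-r/8}hh''^2\le C\varepsilon^{1/4}\sigma^2, \tag{3.2}$$
$$\int_0^\eta g'^2\le C\eta\,\omega^2+C\varepsilon^{1/4}\sigma^2\qquad(0<\eta\le\tfrac12). \tag{3.3}$$

*Proof.* By (2.3), $|g|\le C\varepsilon$. By (2.2) and (2.4), every subinterval $I$, with mass $\mu=\int_Ih$, satisfies
$$\int_Ihh'''^2\le C\omega^2+Cr^2\mu,\qquad \int_Ih|h'''|\le C\omega\sqrt\mu+Cr\mu. \tag{3.4}$$
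Lemma 2(b) with $L=r/2$ gives
$$|S|\le Cr^{-3/2}\varepsilon\sigma\le C\sigma^2\ \text{ on }[-r/2,0],\qquad \int_{-r/4}^{-r/8}hh''^2\le Cr^{-3/2}\varepsilon\sigma^2. \tag{3.5}$$
This already bounds the second integral in (3.2).

If $\sigma\ge\varepsilon^{1/2}$, all the remaining claims follow from (3.5) and from $\int g'^2\le C\varepsilon^2\le C\varepsilon\sigma^2$. From now on assume $\sigma\le\varepsilon^{1/2}$. Then $\sigma\ll r$ and $\sigma^{5/2}\le\varepsilon^{1/4}\sigma^2$.

*Step 1: the meniscus persists down to scale $\sigma$.* We claim that, for a large constant $K$ and $\ell=K\sigma$,
$$y^2/100\le h(y)\le100y^2 \tag{3.6}$$
on $[\ell,1/2]$. The inequalities hold on $[1/4,1/2]$, because $y^2/2\le Q\le3y^2/2$.

Suppose that they hold on $[z,1/2]$, where $\ell\le z\le1/4$. The constants in the following estimates do not depend on $K$. By (2.4), $\int_z^{1/2}y^2g'''^2\le C\omega^2$. Interpolation gives $|g'|+|g''|\le C\omega$ on $[1/4,1/2]$. Integrating to the left, we obtain
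$$|g''(y)|\le C\omega y^{-1/2},\qquad |g'(y)|\le C\omega\qquad(z\le y\le\tfrac12). \tag{3.7}$$
For large $K$ and small $r$, it follows that
$$\tfrac12\le h''(z)\le4,\qquad z/2\le h'(z)\le4z. \tag{3.8}$$

On $[0,z]$ we have $h\le Cz^2+C\varepsilon z^{1/2}\le Cz^{3/2}$, so $\int_0^zh\le Cz^{5/2}$. By (3.4) and (3.5),
$$|S(z)|\le C\sigma^2+C\sigma z^{5/4}+Crz^{5/2}\le C(K^{-1}+r)z^2\le z^2/16 .$$
Since $h=(S+\frac12h'^2)/h''$, we get $z^2/64\le h(z)\le17z^2$. This strictly improves (3.6), and the claim follows by continuity.

We now fix $K$. All the estimates above hold with $z=\ell$.

*Step 2: the film.* Choose $y_0\in[-r/2,-r/4]$ where $h+h'^2\le C\varepsilon^2/r\le C\sigma^2$. Let $I=[y_0,\ell]$. Then $\int_Ih\le C\sigma^2$, and $h+h'^2\le C\sigma^2$ at both endpoints. By (3.4) and (3.5), Lemma 2(a) applies with $\Sigma=C\sigma^2$. It gives
$$|h'|\le C_1\sigma\ \text{ on }I,\qquad \int_Ihh''^2\le C\sigma^3 .$$
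By Cauchy–Schwarz, $\int_Ih|h''|\le C\sigma^{5/2}$. Hence
$$\int_Ih'^2=[hh']-\int_Ihh''\le C\sigma^{5/2}.$$
This proves (3.2).

We also have $|g'|\le C\sigma$ on $[0,\ell]$, so $\int_0^\ell g'^2\le C\sigma^3$. Together with (3.7), this proves (3.3).

*Step 3: the stress at the edge.* Let $I'=[-9C_1\sigma,\ell]\subset I$. Note that $h(\ell)>\sigma^{5/2}$. If $h\ge\sigma^{5/2}$ on an interval $[z,\ell]\subset I'$, then
$$\int_z^\ell|h'''|\le\Big(\int_Ihh'''^2\Big)^{1/2}\Big(\int_z^\ell\frac1h\Big)^{1/2}\le C\sigma^{1/4}.$$
By (3.8), we then have $\frac14\le h''\le5$ on $[z,\ell]$. The slope bound forces $\ell-z\le8C_1\sigma$, so $[z,\ell]\ne I'$.

There is therefore a largest $z\in I'$ with $h(z)=\sigma^{5/2}$. At this point
$$S(z)\le h(z)h''(z)\le5\sigma^{5/2}.$$
The slope bound also gives $h\le C\sigma^2$ on $I'$, so $\int_{I'}h\le C\sigma^3$. By (3.4), $|S(0)-S(z)|\le C\sigma^{5/2}$. This proves (3.1). ∎

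## 4. Improvement of the excess

**Proposition 4.** *There are $\theta\in(0,\frac1{10}]$, $C_*$ and $r_*>0$, depending only on $M$, with the following property. Let $r\le r_*$ and $\varepsilon=r^{N-3/2}$. Let $Q$ be $r$-admissible, and let $h$ be a smooth positive solution on $\{-1<t\le0,\ -r\le y\le1\}$ with*
$$\mathcal E(Q;(-1,0];r,1)\le\varepsilon^2 .$$
*Then there is a profile $\tilde Q$ with $|\tilde s(0)-s(0)|+|\tilde a(0)-a(0)|\le C_*\varepsilon$ and*
$$\mathcal E(\tilde Q;(-\theta^2,0];\theta^2r,\theta)\le\theta^{2N}\varepsilon^2 .$$

*Proof.* Take any sequence of such $(h,Q,B,r)$ with $r\to0$; we omit the index. We shall construct profiles $\tilde Q$ along a subsequence, within distance $C_*\varepsilon$ of $Q$, such that for each $\theta\le\frac1{10}$
$$\limsup\ \varepsilon^{-2}\,\mathcal E(\tilde Q;(-\theta^2,0];\theta^2r,\theta)\le C_0\theta^{2N+1}. \tag{4.1}$$
The constants $C_*$ and $C_0$ will not depend on $\theta$ or on the sequence. Choosing $\theta$ with $C_0\theta<1$ then proves the proposition by contradiction.

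We may assume that $s(0)=0$ and $a_2(0)\to\alpha\in[\frac34,\frac54]$.

*Step 1: the linear limit.* In this step we regard $g$ as a function of $(y,t)$.

By (2.3), $g/\varepsilon$ is bounded in $L^\infty_tH^1(0,1)$. Averaging over $[-\varepsilon^{2/3},0]$ gives $0<g(0,t)\le C\varepsilon^{4/3}$.

For fixed $\eta>0$ we eventually have $h\ge\eta^2/4$ on $[\eta,1]$. There $g/\varepsilon$ is bounded in $L^2_tH^3$ by (2.4), and its time derivative is bounded in $L^2_tH^{-1}$ by (2.7). By the Aubin–Lions lemma, along a subsequence,
$$g/\varepsilon\to\gamma\quad\text{weakly-}*\text{ in }L^\infty_tH^1(0,1)\ \text{ and strongly in }L_t^2H^2(\eta,1)$$
for every $\eta>0$. The limit satisfies $\gamma(0,t)=0$ and $\int_0^1\gamma_y^2\le2$.

In the sense of distributions,
$$g_t-\dot sg_y+\tfrac12(h^2-H^2)_{yyyy}-\tfrac32(h_y^2-H_y^2)_{yy}+\tfrac B2(h^2-H^2)_{yy}=-R1_{\{y>0\}} .$$
Let $\zeta\in C_c^\infty((-1,1)\times(-1,0))$. Test this equation with $\zeta(y,t)\chi_0(y/r)$, where $\chi_0=1$ on $[0,\infty)$ and $\chi_0=0$ on $(-\infty,-\frac12]$.

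The region $y<0$ and the terms quadratic in $g$ contribute $O(r^{-4}\varepsilon^2)$. The remaining terms containing $\dot s$, $B$ or $R$ contribute $O(r\varepsilon)$. Dividing by $\varepsilon$ and passing to the limit, we obtain
$$\iint_{y>0}\big(-\gamma\zeta_t+\alpha y^2\gamma\,\zeta_{yyyy}-6\alpha y\gamma_y\zeta_{yy}\big)=0 .$$
The test function need not vanish at $y=0$.

Take $\zeta=\beta_y$, with $\beta$ in the same class, and put $w=\gamma_y$. Integrating by parts and using $\gamma(0,t)=0$ gives
$$\iint_{y>0}w\,(\beta_t-\alpha\mathcal L^2\beta)=0,$$
where $\mathcal L=y\partial_y^2+\partial_y$, so that $\mathcal L^2=\partial_y^2\,y^2\partial_y^2$.

Under the substitution $y=|\xi|^2/4$ with $\xi\in\mathbb R^2$, the operator $\mathcal L$ becomes the radial Laplacian, and $dy$ becomes a constant multiple of $d\xi$. A smooth radial function is a smooth function of $y$, and its $C^k$ norm in $y$ is controlled by its $C^{2k}$ norm in $\xi$ [15]. Averaging test functions over rotations, we see that $w$ is an $L^\infty_tL^2_\xi$ distributional solution of
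$$w_t+\alpha\Delta_\xi^2w=0\qquad\text{in }\{|\xi|<2\}\times(-1,0).$$

By the interior estimates for this constant-coefficient parabolic equation, $\gamma$ is smooth on $[0,\frac12]\times[-\frac12,0]$, with universal bounds on each derivative. Moreover,
$$\gamma_t+\alpha(y^2\gamma_{yyy})_y=0. \tag{4.2}$$
Indeed, the left side is independent of $y$ and vanishes at $y=0$.

Let $\gamma^N=\sum_{j=1}^N\gamma_j(t)y^j$ consist of the Taylor terms $y^jt^k$ of $\gamma$ at the origin with $j+2k\le N$. By homogeneity, $\gamma^N$ solves (4.2). The remainder $\tilde\gamma=\gamma-\gamma^N$ satisfies
$$|\tilde\gamma_y|+\theta|\tilde\gamma_{yy}|\le C\theta^N\qquad\text{on }[0,2\theta]\times[-3\theta^2,0]. \tag{4.3}$$

*Step 2: the new profile.* Define $\tilde Q$ by
$$\tilde s(0)=-\frac{\varepsilon\gamma_1(0)}{2\alpha},\qquad \tilde a_j(0)=a_j(0)+\varepsilon\gamma_j(0).$$
This determines $C_*$, and $\tilde Q$ satisfies (2.2).

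The quotient $(\tilde s-s,\tilde a-a)/\varepsilon$ converges uniformly on $[-1,0]$ to a solution $(\hat s,\hat a)$ of the linearization of (2.1) at $Q=\alpha y^2$, $B=0$. Put $\hat Q=-2\alpha\hat sy+\sum\hat a_jy^j$. The linearized system reads
$$\frac{d\hat s}{dt}=6\hat a_3,\qquad \sum_j\frac{d\hat a_j}{dt}\,y^j=-\alpha\big(y^2(\hat Q_{yyy}-6\hat a_3)\big)_y .$$
This says that $\hat Q$ solves (4.2). On polynomials of degree at most $N$, equation (4.2) is a linear ODE. Since $\hat Q=\gamma^N$ at $t=0$, we conclude that $(\tilde Q-Q)/\varepsilon\to\gamma^N$.

We have $|\tilde H_x-H_x|+|\tilde v-v|\le C\varepsilon$. The mass of $h$ between $s$ and $\tilde s$ is $O(\varepsilon^2)$. Hence
$$\mathcal E(\tilde Q;(-1,0];r/2,1/2)\le C\varepsilon^2 .$$

From now on, $Q,s,y,g,v,U,W$ and $Z$ refer to the new profile. Thus $g/\varepsilon\to\tilde\gamma$ in $L^2_tH^2(\eta,\frac12)$ for every $\eta>0$.

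Lemma 3 applies at each time. Since $\varepsilon^{1/4}\le r^8$,
$$\int_{-1}^0\omega^2\,dt\le C\varepsilon^2,\qquad \int_{-1}^0\varepsilon^{1/4}\sigma^2\,dt\le Cr^5\varepsilon^2. \tag{4.4}$$
In particular, (3.3) excludes concentration at $y=0$. Therefore
$$g_x/\varepsilon\to\tilde\gamma_y\quad\text{strongly in }L^2\big((0,\tfrac12)\times(-1,0)\big). \tag{4.5}$$

*Step 3: weights adapted to the receding edge.* Since $\dot s\ge r$, there is a smooth nondecreasing function $\Psi(x)$ with
$$\Psi=0\ \text{ for }x\le s(-3\theta^2),\qquad \Psi=1\ \text{ for }x\ge s(-2\theta^2),\qquad |\Psi^{(j)}|\le C(\theta^2r)^{-j}\quad(j=1,2).$$
Since $\dot s\le3r$, the function $\Psi$ vanishes where $y\le-r/8$, for all $t\in[-3\theta^2,0]$.

Let $\chi(y)$ be the fourth power of a cutoff that equals $1$ on $[-r/8,\theta]$ and is supported in $(-r/4,2\theta)$. We take it to vary on scale $r$ on the left and on scale $\theta$ on the right. Set
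$$\phi=\Psi(s(t))\chi(y),\qquad \psi=\Psi(x)-\phi,$$
and
$$\mathcal F(t)=\frac12\int\phi g_x^2+\int\Psi Wh=\int\phi e+\int_{y<0}\psi Q_{xx}h .$$
Then $\mathcal F\ge0$ and $\mathcal F(-3\theta^2)=0$. Both $\phi$ and $\Psi$ equal $1$ on the window in (4.1).

The function $\psi$ vanishes at $y=0$, so
$$\frac d{dt}\int_{y<0}\psi Q_{xx}h=\int_{y<0}\big((\psi Q_{xx})_th+(\psi Q_{xx})_xhu\big).$$
Add this to (2.5). Because $\Psi$ does not depend on time, the terms $W\phi_th$ and $W\psi_th$ cancel. We obtain
$$\begin{aligned}
\dot{\mathcal F}+\int\phi hU^2={}&\frac12\int(\phi_t+v\phi_x)g_x^2-\int hU(\phi_{xx}g_x+2\phi_xg_{xx})\\
&+\int_{y<0}k\,hu+\int_{y<0}\psi Q_{xxt}h+\int\phi Z,
\end{aligned}\tag{4.6}$$
where $k=Q_{xx}\Psi'+\psi Q_{xxx}$.

*Step 4: estimating (4.6).* We integrate from $-3\theta^2$ to any time $t\le0$. The bounds below are uniform in $t$, and $\theta$ is fixed as $r\to0$.

The last two terms contribute $O(r\varepsilon^2)$, by (2.2)–(2.4) and (2.6).

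For the third term, we have $|k|\le C_\theta r^{-1}$ and $|k_x|\le C_\theta r^{-2}$, and $k=0$ for $y\le-r/4$. At the edge, $k=Q_{xx}\Psi'\ge0$, so the one-sided bound (3.1) suffices. With (3.2), it gives
$$\int_{y<0}k\,hu=(kS)\big|_{y=0}-\int_{y<0}k_xS+B\int_{y<0}khh_x\le C_\theta r^{-2}\varepsilon^{1/4}\sigma^2+C_\theta r\varepsilon^2 .$$
By (4.4), its time integral is at most $o(\varepsilon^2)$.

In the first two terms, note that $|\phi_t+v\phi_x|\le C\theta^{-2}$. In $\{y<0\}$, the derivatives of $\chi$ are supported in $[-r/4,-r/8]$. By (3.2), (4.4) and Cauchy–Schwarz, the region $y<0$ contributes at most
$$C_\theta r^5\varepsilon^2+Cr^{-2}\varepsilon\,(r^5\varepsilon^2)^{1/2}=o(\varepsilon^2).$$

For $0<y<2\theta$ we have $\phi_x^2\le C\theta^{-2}\phi$ and $\phi_{xx}^2\le C\theta^{-4}\phi$, and $h\le C\theta^2$ when $r$ is small. By Young's inequality, this region contributes at most $\frac12\iint\phi hU^2$ plus
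$$C\int_{-3\theta^2}^0\Big(\theta^{-2}\int_0^{2\theta}g_x^2\,dy+\int_\theta^{2\theta}g_{xx}^2\,dy\Big)dt .$$
By (4.3), (4.5) and the convergence in $L_t^2H^2(\theta,\frac12)$, this expression is at most $(C\theta^{2N+1}+o(1))\varepsilon^2$, with $C$ independent of $\theta$.

Absorbing $\frac12\iint\phi hU^2$ into the left side of (4.6) proves (4.1). ∎

## 5. Proof of Theorem C

To start the iteration, we show that the rest of the solution has little influence near the edge for a short time.

**Lemma 5.** *Let $G=0$, let $Q$ be $r$-admissible, and let $0<T\le1$. Let $h$ be a positive solution on a region containing $\{|y|\le1,\ 0\le t\le T\}$. Suppose that $|g|\le\frac1{16}$ on this set and that $F:=\mathcal E(Q;[0,T];1,1)\le A$. Then*
$$\mathcal E(Q;[0,T];\tfrac12,\tfrac12)\le C\int_{-1}^1e\big|_{t=0}+Cr^{2N+2}+C_AT^{1/8}F .$$

*Proof.* Use (2.5) with $\phi=\chi(y)$, where $\chi$ is a cutoff equal to $1$ on $[-\frac12,\frac12]$ and supported in $(-\frac34,\frac34)$. Since $\int_{-1}^0g^2\le\int_{-1}^0h$, Poincaré's inequality gives $\int_{-1}^1g^2\le CF$.

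By (2.4), (2.6) and Cauchy–Schwarz, the time integral of the right side of (2.5) is at most
$$CTF+Cr^{2N+2}+CF^{1/2}\Big(TF+\int_0^T\!\!\int_{\operatorname{supp}\chi'}hg_{xx}^2\Big)^{1/2}.$$

Let $D(t)=\int_{-1}^1hU^2$ and $\Sigma(t)=\sqrt{F(D(t)+F)}$. On $[\frac12,1]$ we have $h\ge\frac1{16}$, so (2.4) and interpolation give $\int_{1/2}^1g_{xx}^2\le C\Sigma$. On the left, Lemma 2(b) gives $\int_{-3/4}^{-1/2}hh_{xx}^2\le C\Sigma^{3/2}$. Finally, Hölder's inequality gives
$$\int_0^T(\Sigma+\Sigma^{3/2})\,dt\le C\big(T^{1/2}F+T^{1/4}F^{3/2}\big)\le C_AT^{1/4}F .$$
The lemma follows. ∎

*Proof of Theorem C.* Replacing $h$ by $h(x+Gt,t)$, and adjusting $d,\tau,\Lambda$, we may assume $G=0$. The transformation $h\mapsto\mu h(\lambda x,\mu\lambda^4t)$ changes only the value of $B$ in the equation. So we may also assume $\varphi''(0)=\varphi'''(0)=2$.

Let $a_j^*$ be the Taylor coefficients of $\varphi$ at $0$, and put $M=1+|B|+\max_{j\le N}|a_j^*|$. Let $Q$ be the profile with $s(0)=0$ and $a(0)=a^*$. Its rescaling by any small $\rho$ is $\rho$-admissible.

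Suppose that a solution $h$ as in the theorem exists. We shall choose constants $K$, $\rho_0$, $T\le\tau$ and $\delta$, in this order, and reach a contradiction. Constants may now depend on $\varphi$.

*Step 1: reaching small excess.* For $\sqrt T\le\rho\le\rho_0$, put
$$F(\rho)=\mathcal E(Q;[0,T];\rho,\rho).$$
At $t=0$ we have $\int_{-\rho}^\rho e\le C(\delta+\rho^{2N+1})$. After rescaling by $\rho$, Lemma 5 gives
$$F(\rho/2)\le C(\delta+\rho^{2N+1})+C_A(T/\rho^2)^{1/8}F(\rho), \tag{5.1}$$
provided that $F(\rho)\le A\rho^3$ and $|g|\le\rho^2/16$ on the window.

Let $\nu=2N+\frac12$. Choose $K\ge2$ so that $C_AK^{-1/4}\le2^{-\nu-1}$ for $A=1$. Then choose $\rho_0<d/2$ so small that:

* $C\rho^{2N+1}\le\frac14(\rho/2)^\nu$ for all $\rho\le\rho_0$;
* for $\rho\le\rho_0$, the bound $F(\rho)\le\rho^\nu$ implies the hypotheses of (5.1) with $A=1$, as (2.3) allows;
* $|m-H(\cdot,0)|\le\rho_0^2/32$ for $|x|\le2\rho_0$.

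We will take $T$ small, and then $\delta$ so small that $C\delta\le\frac14T^{\nu/2}$.

By (1.3), $F(\rho_0)$ is bounded independently of $T$ and $\delta$. Also, $h$ is bounded in $L^\infty_tH^1$ and $h_t$ is bounded in $L_t^2H^{-1}$. Interpolation gives
$$\|h(t)-h(t')\|_{L^\infty}\le C_\Lambda|t-t'|^{1/8}. \tag{5.2}$$
Hence $|g|\le\rho_0^2/16$ on the largest window when $T$ is small. So (5.1) applies at $\rho_0$ with a fixed value of $A$. For small $T$ it gives $F(\rho_0/2)\le(\rho_0/2)^\nu$.

If $\rho\ge K\sqrt T$ and $F(\rho)\le\rho^\nu$, then (5.1) and our choices give $F(\rho/2)\le(\rho/2)^\nu$. Put $r_0=\sqrt T$. Halving repeatedly, we find $\rho\in[r_0,Kr_0]$ with $F(\rho)\le(Kr_0)^\nu$. For small $T$, it follows that
$$\mathcal E(Q;(T-r_0^2,T];r_0^2,r_0)\le r_0^{2N}.$$

*Step 2: iteration.* Let $r_k=\theta^kr_0$, with $r_0\le r_*$. We construct profiles $Q^0=Q,Q^1,Q^2,\dots$ such that
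$$\mathcal E(Q^k;(T-r_k^2,T];r_k^2,r_k)\le r_k^{2N}. \tag{5.3}$$

Given $Q^k$, translate time $T$ to $0$ and rescale by $r_k$. Then (5.3) becomes the excess hypothesis of Proposition 4 with $r=r_k$. If the rescaled profile is admissible, the proposition provides $Q^{k+1}$. In the original variables,
$$|s^{k+1}(T)-s^k(T)|\le C_*r_k^{N-1/2},\qquad |a_j^{k+1}(T)-a_j^k(T)|\le C_*r_k^{N+1/2-j}\le C_*r_k^{1/2}.$$
These increments are summable, so $|a^k(T)-a^*|\le Cr_0^{1/2}$ for every $k$. For small $T$, admissibility therefore persists and the induction continues indefinitely.

The points $s^k(T)$ converge to some $x_*\in J$. By (5.3), the mean of $h(\cdot,T)$ over $[s^k(T)-r_k^2,\,s^k(T)]$ is at most $r_k^{2N-2}$. Hence $h(x_*,T)=0$, which contradicts positivity. ∎

## 6. Global results

### 6.1. Standard facts

While $h>0$, both problems are nondegenerate quasilinear parabolic problems. They have unique local solutions, smooth for $t>0$, which continue as long as $\min h$ stays away from zero. For $B=G=0$, see [3] and [5, Theorem 1.1]. The gravity terms are of lower order and do not affect this theory.

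On $\mathbb T$, mass is conserved and
$$\frac d{dt}\,\frac12\int(h_x^2-Bh^2)=-\int h(u-G)^2 .$$
This energy is coercive at fixed mass, by the Gagliardo–Nirenberg inequality.

Under (1.2), the function $h_{xx}-P+Gx$ vanishes at $\pm1$ and has derivative $u$. Hence
$$\frac d{dt}\int\Big(\tfrac12h_x^2+(P-Gx)h\Big)=-\int hu^2. \tag{6.1}$$
This energy is coercive because $h(\pm1)=1$.

In both cases, (1.3) holds as long as the solution exists, with $\Lambda$ depending only on $\|h_0\|_{H^1}$, $\tau$ and the parameters. If $T_*<\infty$, then $h$ extends continuously to $T_*$ by (5.2). The continuation criterion shows that $h(\cdot,T_*)$ has a zero.

### 6.2. Proof of Theorem A

Let $f(x_0)=0$. As $\kappa\downarrow0$, the functions $(f-\kappa)_+/(1-\kappa)$ converge to $f$ in $H^1$. They vanish near $x_0$, and in the second case they equal $1$ at $\pm1$.

Fix a small $\kappa$. Let $\chi$ be a cutoff that equals $1$ near $x_0$ and is supported where $f<\kappa$. For small $\kappa'>0$, put
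$$m=\frac{(f-\kappa)_+}{1-\kappa}+\kappa'(x-x_0)_+^2(1+x-x_0)\chi(x).$$
Then $m\ge0$ and $\|m-f\|_{H^1}<\eta$. Near $x_0$, the function $m$ is a translate of a receding meniscus.

By §6.1, one value of $\Lambda$ serves for all data within $H^1$ distance $1$ of $m$. By Theorem C, data sufficiently close to $m$ have $T_*\le\tau$. ∎

### 6.3. Proof of Theorem B

By reflection we may assume $G<0$. Suppose that $T_*=\infty$. We show that $h$ comes arbitrarily close to a receding meniscus. The use of times of small dissipation follows [5].

By (6.1), there are times $t_k\to\infty$ such that $h_k=h(t_k)$ is bounded in $H^1$ and $\int h_ku_k^2\to0$. Along a subsequence, $h_k\to f$ uniformly and weakly in $H^1$. Here $f\ge0$ and $f(\pm1)=1$.

On compact subintervals of $\{f>0\}\subset[-1,1]$, the sequence is bounded in $H^3$ and so converges in $C^2$. Hence $f$ is a cubic with $f'''=-G$ on each component of $\{f>0\}$. On the components containing $\pm1$, we have $f''=P-Gx$.

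The stresses satisfy $S_k'=h_ku_k-Gh_k\to-Gf$ in $L^1$, and $S_k(1)$ converges. Thus $S_k\to S_\infty$ uniformly. We have $S_\infty'=-Gf$ everywhere, and $S_\infty=ff''-\frac12f'^2$ on $\{f>0\}$.

*The contact angles vanish.* Let $x_0\in(-1,1)$ be an endpoint of a component. Suppose that the one-sided slope of $f$ there is nonzero. Then $S_\infty(x_0)<0$, so $S_k<0$ on a fixed neighbourhood of $x_0$ for large $k$.

Since $S=2h^{3/2}(\sqrt h)''$, the functions $\sqrt{h_k}$ are concave on that neighbourhood, and so is $\sqrt f$. A nonnegative concave function with an interior zero vanishes identically, which is a contradiction. Hence the slope is zero, and $S_\infty(x_0)=0$.

*There is a dry interval.* A nonzero cubic cannot have two double zeros. So every component contains $-1$ or $1$, and $\{f=0\}$ is either empty or an interval $[x_-,x_+]$.

If this set were empty or a single point, then $f$ would be $C^1$ with $f''=P-Gx$ throughout. The boundary values would then give
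$$f=1+\tfrac P2(x^2-1)-\tfrac G6(x^3-x),\qquad f(0)=1-\tfrac P2<0,$$
which is impossible. Therefore $x_-<x_+$.

Since $f\ge0$, we have $P-Gx_-\ge0$. As $G<0$, the right derivatives at $x_+$ satisfy
$$f''=P-Gx_+>0,\qquad f'''=-G>0 .$$
Thus $f(x_++\cdot)$ is a receding meniscus on a small interval.

*The convergence is strong.* We now know that $f\in C^{1,1}$ and that $S_\infty=ff''-\frac12f'^2$ almost everywhere. Pass to the limit in
$$\int_{-1}^1S_k=[h_kh_k']_{-1}^1-\tfrac32\int_{-1}^1h_k'^2$$
and compare with the same identity for $f$. This gives $\int h_k'^2\to\int f'^2$, so $h_k\to f$ in $H^1$.

By (6.1), the solutions $h(x_++x,t_k+t)$ satisfy (1.3) with $\tau=1$ and with $\Lambda$ independent of $k$. For large $k$, this contradicts Theorem C. ∎

### 6.4. Three consequences

In this subsection the domain is $\mathbb T$ and $B=G=0$.

**Explicit data.** Let $F=\frac12+\cos x$. For all sufficiently small $\delta>0$, the analytic datum
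$$h_0=\big(F+\sqrt{F^2+\delta}\,\big)^2$$
pinches off in finite time. Indeed, $h_0\to4F_+^2$ in $H^1$ as $\delta\to0$. At $x=-2\pi/3$ we have $F=0$, $F'>0$ and $F''>0$. So the limit is a receding meniscus there, and Theorem C applies.

**A sharp energy threshold.** Among functions of mean one that have a zero, the minimum of $\int f'^2$ is $6/\pi$. It is attained by $f=\frac3{2\pi^2}x(2\pi-x)$ on $[0,2\pi]$. Hence positive data of mean one with $\int h_0'^2<6/\pi$ never pinch off.

This elementary criterion is optimal. Apply Theorem A to the minimizer $f$, and normalize the mean, which only rescales time. For every $E>6/\pi$, we obtain data of mean one with $\int h_0'^2<E$ that pinch off in finite time.

**The free boundary problem.** Let $h$ be a smooth positive solution on $\mathbb T\times[0,T]$. Matioc and Prokert [13] proved the following for small $\kappa$. The one-phase Hele-Shaw flow with unit surface tension that starts from $\{|z|<\kappa h(x,0)\}$ exists for $t\le T/\kappa$. It has the form $\{|z|<\kappa h_\kappa(x,\kappa t)\}$, and $h_\kappa\to h$ uniformly as $\kappa\to0$.

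Apply this to a pinching solution, with $T$ close to $T_*$. For every $\eta>0$, all sufficiently slender threads with this initial shape thin to less than $\eta$ times their initial minimal width before time $T_*/\kappa$.

## References

1. R. Almgren, A. Bertozzi, M. P. Brenner, *Stable and unstable singularities in the unforced Hele-Shaw cell*, Phys. Fluids 8 (1996), 1356–1370.
2. E. Beretta, M. Bertsch, R. Dal Passo, *Nonnegative solutions of a fourth-order nonlinear degenerate parabolic equation*, Arch. Rational Mech. Anal. 129 (1995), 175–200.
3. F. Bernis, A. Friedman, *Higher order nonlinear degenerate parabolic equations*, J. Differential Equations 83 (1990), 179–206.
4. P. Constantin, T. F. Dupont, R. E. Goldstein, L. P. Kadanoff, M. J. Shelley, S.-M. Zhou, *Droplet breakup in a model of the Hele-Shaw cell*, Phys. Rev. E 47 (1993), 4169–4181.
5. P. Constantin, T. Elgindi, H. Nguyen, V. Vicol, *On singularity formation in a Hele-Shaw model*, Comm. Math. Phys. 363 (2018), 139–171.
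6. R. Dharma, M. C. Dallaston, M. A. Fontelos, B. H. Bradshaw-Hajek, S. W. McCue, *Self-similar rupture of a thin viscous filament in a Hele-Shaw cell*, arXiv:2611.25298.
7. T. F. Dupont, R. E. Goldstein, L. P. Kadanoff, S.-M. Zhou, *Finite-time singularity formation in Hele-Shaw systems*, Phys. Rev. E 47 (1993), 4182–4196.
8. F. Gancedo, E. García-Juárez, S. V. Haziot, N. Patel, R. M. Strain, *Nonlinear stability of 3D Muskat bubbles*, arXiv:2609.30197.
9. F. Gancedo, E. García-Juárez, N. Patel, R. M. Strain, *On nonlinear stability of Muskat bubbles*, arXiv:2312.14323.
10. L. Giacomelli, H. Knüpfer, F. Otto, *Smooth zero-contact-angle solutions to a thin-film equation around the steady state*, J. Differential Equations 245 (2008), 1454–1506.
11. R. E. Goldstein, A. I. Pesci, M. J. Shelley, *Topology transitions and singularities in viscous flows*, Phys. Rev. Lett. 70 (1993), 3043–3046.
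12. B. Hilder, J. Jansen, *Finite-time rupture for the thin-film equation for $0<n<1$*, arXiv:2612.11577.
13. B.-V. Matioc, G. Prokert, *Hele-Shaw flow in thin threads: a rigorous limit result*, Interfaces Free Bound. 14 (2012); arXiv:1207.3089.
14. R. J. McCann, C. Seis, *The spectrum of a family of fourth-order nonlinear diffusions near the global attractor*, Comm. Partial Differential Equations 40 (2015), 191–218.
15. H. Whitney, *Differentiable even functions*, Duke Math. J. 10 (1943), 159–160.
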